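# The oracle complexity of nonsmooth nonconvex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the randomized query complexity of finding a $(\delta,\epsilon)$-Goldstein stationary point of a Lipschitz function on $\mathbb R^d$, whenever $d$ and $1/\epsilon$ are at least polylogarithmic. With exact values and gradients it is
$$\frac1{\delta\epsilon}\,\min\Big\{d^2,\ \frac{\sqrt d}{\epsilon},\ \frac1{\epsilon^2}\Big\}.$$
We also determine the complexity with values alone and with gradients alone. The first two terms come from new algorithms. The lower bounds hold for all randomized algorithms.

## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be $L$-Lipschitz with $f(0)-\inf f\le\Delta$. A point $x$ is *$(\delta,\epsilon)$-stationary* if some convex combination of Clarke subgradients at points within distance $\delta$ of $x$ has norm at most $\epsilon$.

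A *value oracle* returns $f(x)$. A *gradient oracle* returns $\nabla f(x)$ where it exists, and some Clarke subgradient elsewhere. Let $Q_{\rm val}$, $Q_{\rm grad}$ and $Q_{\rm both}$ be the least numbers of queries with which a randomized algorithm, given the first oracle, the second, or both, outputs a $(\delta,\epsilon)$-stationary point of every such $f$ with probability at least $2/3$. Algorithms are arbitrary measurable rules. By rescaling, these numbers depend only on $d$ and
$$\kappa=L/\epsilon,\qquad N=\Delta/(\delta\epsilon).$$
Assume $\kappa,N\ge1$ and put $\lambda=\log(3d\kappa N)$.

### Previous results

Zhang, Lin, Jegelka, Sra and Jadbabaie [1] proved the upper bound $\tilde O(N\kappa^2)$ and asked whether it is optimal. The best upper bounds since then are:

- $Q_{\rm grad}=O(N\kappa^2)$, by Cutkosky, Mehta and Orabona [2];
- $Q_{\rm val}=O(Nd\kappa^2)$, by Kornowski and Shamir [3];
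- $Q_{\rm both}=\tilde O(Nd\kappa)$, by Davis, Drusvyatskiy, Lee, Padmanabhan and Ye [4], who remove the factor $\kappa$ for weakly convex functions.

Kornowski [6], improving the bound $\Omega(\kappa^2)$ of [5], recently proved a first-order lower bound of $\Omega(N\kappa^2)$. It applies to zero-respecting algorithms, in dimension $\Theta(N\kappa^2)$, when $N\lesssim\kappa^2$. For exact values, Xia and Yuan [7] proved $Q_{\rm val}=\Omega(d\min\{N,\kappa^2\})$ in sufficiently high dimension. They list the exact-value complexity and the optimal dependence on $\Delta$ as open problems. Deterministic algorithms need exponentially many queries [8, 9].

### Main result

**Theorem 1.** There is an absolute constant $C$ such that, if $N\ge C$ and $\min\{d,\kappa\}\ge C\lambda^2$, then up to a factor $C\lambda^7$ in each direction,
$$Q_{\rm val}\approx N\,d\min\{d,\kappa^2\},\qquad Q_{\rm grad}\approx N\,\kappa\min\{\sqrt d,\kappa\},$$
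$$Q_{\rm both}\approx N\min\{d^2,\ \kappa\sqrt d,\ \kappa^2\}.$$
The upper bounds hold for all $d,\kappa,N\ge 1$.

For $L=\Delta=1$ this reads:

| dimension | values | gradients | both |
|---|---|---|---|
| $d\le\epsilon^{-2/3}$ | $d^2/(\delta\epsilon)$ | $\sqrt d/(\delta\epsilon^2)$ | $d^2/(\delta\epsilon)$ |
| $\epsilon^{-2/3}\le d\le\epsilon^{-2}$ | $d^2/(\delta\epsilon)$ | $\sqrt d/(\delta\epsilon^2)$ | $\sqrt d/(\delta\epsilon^2)$ |
| $d\ge\epsilon^{-2}$ | $d/(\delta\epsilon^3)$ | $1/(\delta\epsilon^3)$ | $1/(\delta\epsilon^3)$ |

The upper bounds in the last row are the results of [2, 3] stated above. Everything else is proved here. In particular, up to logarithms:

- The rate of [1] is optimal among all randomized algorithms exactly when $d\gtrsim\kappa^2$. The restriction $N\lesssim\kappa^2$ is not needed.
- A Goldstein descent step for an arbitrary Lipschitz function costs only $d^2$ function values. Its cost is polylogarithmic in $1/\epsilon$, where earlier bounds were polynomial.
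- For $d\ge\kappa^2$, the stochastic zeroth-order method of [3] is optimal even when values are exact.
- Having both oracles is no better than having the better one.

Some condition on $d$ is necessary. For $d=1$, a bracketing search for a local minimum of $f+\epsilon|\cdot|$ on $\delta\mathbb Z$ succeeds with $O(\log 2N)$ values. The theorem counts queries with exact real answers; we make no claim about running time.

### Conventions and standard facts

The letters $c,C$ denote positive absolute constants, and $|\cdot|$ is the Euclidean norm. "W.h.p." means with probability at least $1-\exp(-A\lambda)$, where $A$ can be made any large constant. Other notation is local to each section. Besides Chernoff bounds and the Vapnik–Chervonenkis (VC) theorem, we use the following.

- **(F1)** [17] Under a log-concave law, a halfspace containing the mean has mass at least $1/e$. A log-concave real variable satisfies $\mathbb E|\zeta|\ge c(\mathbb E\zeta^2)^{1/2}$.
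- **(F2)** [18] Let $X$ be an isotropic Gaussian of variance $s^2$ on an affine subspace, conditioned on a convex set. Then $\Pr(\langle g,X-\mathbb EX\rangle\ge t)\le \exp(-t^2/2s^2)$ for $|g|\le1$ and $t\ge0$.
- **(F3)** [19] If a convex body in $\mathbb R^d$ has centroid $\mu$ and covariance $\Sigma$, each of its points $v$ satisfies $(v-\mu)^\top\Sigma^{-1}(v-\mu)\le d(d+2)$.
- **(F4)** [20] If $X,Y$ are $\varrho$-correlated standard Gaussian vectors with $\varrho\ge0$, then $\Pr(X\in A,Y\in B)\le(\Pr(X\in A)\Pr(Y\in B))^{1/(1+\varrho)}$. Hermite components of different degrees are uncorrelated, and those of degree $k$ have correlation at most $\varrho^k$.

## 2. The gradient algorithm

Both new algorithms iterate a *descent routine*. Translate the current point to $0$ and rescale so that $L=\delta=1$ and $\epsilon=1/\kappa$. W.h.p., the routine must either return $y$ with $f(y)\le f(0)-\epsilon/8$ or correctly declare $0$ stationary. At most $8N+1$ calls are then needed.

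If $0$ is not stationary, separation gives a unit vector $u$ with $\langle\nabla f,u\rangle\le-\epsilon$ on the unit ball. The ball $\mathcal T=B(3u/8,\epsilon/8)\subset B(0,1/2)$ then satisfies
$$\langle\nabla f(y),v\rangle\le-\epsilon/4\qquad\text{for all } v\in\mathcal T,\ |y|\le1. \tag{1}$$
As in [4], we search for $\mathcal T$ by cutting planes. The new observation is that a cut that is expensive to find is also deep.

**Proposition 2.** There is a descent routine using $O(\kappa\sqrt d\,\lambda^3)$ gradients.

*Proof.* Maintain a convex set $\mathcal K$, initially $B(0,1/2)$, with weight $\exp(-d|v|^2/2)$. Let $\mu$ be its weighted mean. A *sample* is $g=\nabla f(t\mu+\zeta)$, with $t$ uniform in $[0,1]$ and $\zeta$ uniform in $B(0,\epsilon/64)$. Its *depth* is $X=\langle g,\mu\rangle+\epsilon/4<1$.

In each round, go through the levels $s=2^j\epsilon/32\le1$, $j\ge0$, in increasing order. At level $s$ draw $\lceil C\lambda^2s/\epsilon\rceil$ samples. As soon as one has $X\ge s$, intersect $\mathcal K$ with $\{v:\langle g,v\rangle\le-\epsilon/4\}$ and start a new round. If no level succeeds, return $\mu$.

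If $\mu$ is returned, then w.h.p. $\Pr(X\ge s)\le c\epsilon/(\lambda s)$ at every level. Hence
$$\mathbb EX\le\epsilon/32+\sum_s2s\Pr(X\ge s)\le\epsilon/16.$$
Since $\mathbb E\langle g,\mu\rangle=\mathbb E[f(\mu+\zeta)-f(\zeta)]$, we get $f(\mu)-f(0)\le\epsilon/16-\epsilon/4+\epsilon/32<-\epsilon/8$.

By (1), no cut removes a point of $\mathcal T$. So we may declare $0$ stationary once the weight of $\mathcal K$ falls below $\exp(-d/8)(\epsilon/4)^d$ times its initial value. By (F1) and (F2), a cut at level $s$ multiplies the weight by at most
$$\min\{1-1/e,\ \exp(-ds^2/2)\}\le \exp(-cs\sqrt d).$$
The levels of all cuts therefore sum to $O(\lambda\sqrt d)$. A round ending at level $s$ costs $O(\lambda^2s\kappa)$ queries, and the last round costs $O(\lambda^2\kappa)$. ∎

## 3. The value algorithm

For convex functions, $\tilde O(d)$ values yield a cutting plane [13]; see [14] for star-convex functions. We show that monotonicity in one unknown direction is enough. Fix a small absolute constant $\alpha>0$. Put $n=d+1$ and $a_0=\epsilon/16$.

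**Proposition 3.** Let $G:\mathbb R^n\to\mathbb R$ be 1-Lipschitz, and let $e$ be a given unit vector with $G(e)-G(0)\ge a_0$. With $O(n\lambda^5)$ values one can compute a unit vector $g$ with the following property. Fix any $w$ with $|w|\le n$ such that $\langle\nabla G,w\rangle\le0$ almost everywhere within distance $1/4$ of the segment $[0,e]$. Then w.h.p.
$$\langle g,e\rangle\ge-\alpha\qquad\text{and}\qquad\langle g,w\rangle\le\alpha.$$

**Corollary 4.** There is a descent routine using $O(d^2\lambda^6)$ values.

*Proof.* Maintain a convex body $\mathcal K$, initially $B(0,1/2)$, with centroid $\mu$. If $f(\mu)\le f(0)-\epsilon/8$, return $\mu$. Otherwise let $S=\mathbb E(v,1)(v,1)^\top$ for $v$ uniform in $\mathcal K$, and set
$$F(y,y_0)=f(y)+\tfrac\epsilon4y_0,\quad G(z)=\tfrac12F(S^{1/2}z),\quad w_v=S^{-1/2}(v,1),\quad e=w_\mu.$$
Since $\operatorname{tr}S\le5/4$, the function $G$ is 1-Lipschitz. Also $G(e)-G(0)\ge a_0$. We have $|w_v|^2=1+(v-\mu)^\top\Sigma^{-1}(v-\mu)$, so $|e|=1$, and (F3) gives $|w_v|\le n$ on $\mathcal K$. By (1), $w_v$ satisfies the hypothesis of Proposition 3 for each $v\in\mathcal T\cap\mathcal K$.

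Compute $g$ and intersect $\mathcal K$ with $\{v:\langle g,w_v\rangle\le\alpha\}$. Declare $0$ stationary after $Cd\lambda$ rounds, or if $\mathcal K$ has volume zero.

Suppose $0$ is not stationary. For uniform $v$, the variable $\zeta=\langle g,w_v\rangle$ is log-concave with $\mathbb E\zeta^2=1$, and w.h.p. $\mathbb E\zeta\ge-\alpha$. By (F1),
$$(c-\alpha)/2\le\mathbb E\zeta_+\le\alpha+\Pr(\zeta>\alpha)^{1/2}.$$
For small $\alpha$, each cut thus removes a constant fraction of the volume. On the other hand, each fixed point of $\mathcal T$ survives all rounds w.h.p. By Fubini's theorem and Markov's inequality, half of $\mathcal T$ survives w.h.p. So w.h.p. the routine returns a point before the last round. ∎

### 3.1 A linearity test

We need a dimension-free Gaussian test in the spirit of [16].

**Lemma 5.** There are absolute constants $\eta_0,C_0>0$ with the following property. Let $X,X'$ be independent Gaussian vectors with arbitrary means and covariances $\sigma^2I,\sigma'^2I$, where $\sigma/\sigma'\in[0.99,1.01]$. Suppose $b>0$ and
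$$\Pr\big(|G(X)+G(X')-2G(\tfrac{X+X'}2)|>b\big)\le\eta_0.$$
Then some affine function $A$ satisfies $\Pr(|G(X)-A(X)|\le C_0b)\ge0.99$.

*Proof.* Let $(\tilde X,\tilde X')$ be a conditionally independent copy of $(X,X')$ given $X+X'$. Any two of these four vectors have correlation in $[0,0.55]$.

For a vector $g$ and scalars $\gamma,\gamma'$, put
$$R=G(X)-\langle g,X\rangle-\gamma,\qquad R'=G(X')-\langle g,X'\rangle-\gamma',$$
and define $\tilde R,\tilde R'$ likewise. The variable $E=R+R'-\tilde R-\tilde R'$ does not depend on $(g,\gamma,\gamma')$, and $\Pr(|E|>2b)\le2\eta_0$.

Let $q(s)=\Pr(|R|>s)+\Pr(|R'|>s)$ and $q_0=200^{-4}$. Call $\rho$ *admissible* if $q(\rho)\le q_0$ for some $(g,\gamma,\gamma')$. Large $\rho$ are admissible. It suffices to show that if $\rho\ge C_0b$ is admissible, then so is $\rho/2$.

Let $s\ge\rho$. If $|R|>4s$ and $|E|\le2b$, one of the other three residuals exceeds $s$ in absolute value. The same holds for $R'$. By (F4),
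$$q(4s)\le6q(s)^{5/4}+4\eta_0\le q(s)/32+4\eta_0.$$
Hence $q(4^j\rho)\le32^{-j}+5\eta_0$. Clip the four residuals to $[-4^j\rho,4^j\rho]$, and let $\bar E$ be the resulting version of $E$. Then
$$\mathbb E\bar E^2\le4b^2+32\rho^2(2^{-j}+6\cdot16^j\eta_0).$$
Given any constant $\nu>0$, choose $j$ large, then $\eta_0$ small and $C_0$ large, so that $\mathbb E\bar E^2\le\nu\rho^2$ and $q(4^j\rho)\le\nu$.

Expand the clipped $R,R'$ into Hermite components $R_k,R'_k$. By (F4), each degree $k\ge2$ contributes at least $(2-4\cdot0.55^2)(\mathbb ER_k^2+\mathbb ER_k'^2)$ to $\mathbb E\bar E^2$. If the linear components have gradients $u,u'$, degree one contributes
$$\mathbb E\langle u-u',X-\tilde X\rangle^2\ge0.9\sigma^2|u-u'|^2.$$
So both clipped residuals are within squared $L^2$ distance $C\nu\rho^2$ of affine functions with the same gradient $u$. Absorb these into $(g,\gamma,\gamma')$. By Chebyshev's inequality, the new residuals have $q(\rho/2)\le C\nu$, which is at most $q_0$ for small $\nu$. ∎

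### 3.2 Proof of Proposition 3

We find a segment whose slope is hard to improve, and show that $G$ is almost affine at most small scales near it. The principle that nearly maximal slope forces differentiability is familiar from the work of Preiss [15].

Choose the following parameters in order, with each constant suitably small or large given the earlier ones:

- $\eta=\min\{\eta_0,0.01\}/220$ and $J=\lceil C\lambda\rceil$;
- $\theta=c\lambda^{-3/2}$;
- $\vartheta$, a power of two of order $c\theta/\sqrt n$, and $\beta=c\vartheta$;
- $M=3\lceil1/(\eta\beta^2)\rceil=O(n\lambda^3)$.

A *segment* $(y,r,V)$ joins $y$ to $y+rV$. Its *slope* is $(G(y+rV)-G(y))/r$, which is at most $|V|$.

**Step 1: climbing.** Draw $Y\sim\mathcal N(0,\sigma_0^2I)$ with $\sigma_0=ca_0/(n+\lambda)$. W.h.p. $|Y|\le a_0/4$, so $(Y,1,e)$ has slope at least $a_0/2$. Bisect it $O(\lambda)$ times, keeping the steeper half, until $r\le c\sigma_0/(n+\lambda)$. The result starts at $Y+y_0$ for a dyadic point $y_0\in[0,e]$.

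A *move* from a segment $(y,r,V)$ of slope $a$ is the following experiment. Draw independent $Z,Z'\sim\mathcal N(0,\theta^2I)$ and $t_0$ uniform in $[\frac14,\frac12]$. Put
$$P(t)=y+r\big(Z+t(V+Z')\big).$$
The broken line through $y,\ P(t_0),\ P(t_0+\frac14),\ y+rV$ consists of three segments, with length parameters $t_0r$, $r/4$ and $(\frac34-t_0)r$. The correspondingly weighted average of their slopes is $a$. Each direction is $V$ plus a combination of $Z,Z'$ with coefficients bounded by 4.

Examine these three segments. Then bisect the middle one $M$ times, each time examining both halves and keeping a uniformly random one. The move *improves* if an examined segment has slope above $(1+\eta)a$.

Make moves repeatedly, replacing the current segment by an improving one whenever one is found. Stop after $C\lambda$ consecutive failures or $J$ improvements. This costs $O(J\lambda M)=O(n\lambda^5)$ values.

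W.h.p. all the vectors $Z,Z'$ have norm at most $C\theta\sqrt{n+\lambda}$. Then all directions satisfy $|V|\le2\sqrt n$, so $J$ improvements are impossible. Thus w.h.p. we end at a segment $(y,r,V)$ of slope $a\ge a_0/2$ from which a move improves with probability at most $\eta$. Fix this segment in Steps 2 and 3.

**Step 2: flatness along lines.** Let $t=t_0+U/4$ with $U$ uniform in $[0,1]$. Let $k$ be a uniform integer in $(M/3,2M/3]$, and put $h=2^{-k-2}$. We claim that each of the following fails with probability at most $11\eta$:
$$|G(P(t))-2G(P(t+h/2))+G(P(t+h))|\le\beta arh, \tag{2}$$
$$G(P(t+\vartheta h))-G(P(t))\ge ar\vartheta h/2. \tag{3}$$

Let $s_i$ be the slope of the segment kept after $i$ bisections in a move, and let $D_i=1+\eta-s_i/a$. Given $Z,Z',t_0$, this is a martingale with symmetric increments. If none of the first three segments improves, then $0\le D_0\le4\eta$.

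In that case, stop the martingale when $D_i\ge1/2$ or when a half of the current segment improves. The stopped martingale lies in $[0,1]$. It reaches $1/2$ with probability at most $8\eta$, and its expected squared increments sum to at most 1.

So, outside an event of probability $9\eta$, it is not stopped and all $s_i\ge a/2$. Its increment after step $k$ exceeds $\beta$ in absolute value with probability at most $3/(M\beta^2)\le\eta$. This gives (2) and (3) with $t$ replaced by the left endpoint of the kept interval at depth $k$ and at depth $k+\log_2(1/\vartheta)\le M$, respectively. These endpoints are independent of $Z,Z'$. Because $t_0$ is uniform, their laws are within $2^{-k}\le\eta$ of the law of $t$ in total variation. The claim follows.

**Step 3: a flat Gaussian cell.** Given $k,t$, the vectors $X=P(t)$ and $X'=P(t+h)$ are Gaussian with correlation $\varrho=\cos(\arctan(t+h)-\arctan t)$, so $1-\varrho\asymp h^2$. Generate them from independent standard Gaussian vectors $\xi_0,\xi,\xi'$ by
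$$X=\mathbb EX+r\theta\sqrt{1+t^2}\,\big(\sqrt\varrho\,\xi_0+\sqrt{1-\varrho}\,\xi\big),$$
and the same formula for $X'$ with $t+h$ and $\xi'$. Given $\omega=(k,t,\xi_0)$, they are independent, with laws $\mathcal N(z,\sigma^2I)$ and $\mathcal N(z',\sigma'^2I)$. Here $\sigma\asymp r\theta h$ and $\sigma/\sigma'\in[0.99,1.01]$.

A *trial* draws $\omega$ and then $C(n+\lambda)$ fresh points from $\mathcal N(z,\sigma^2I)$. It computes an affine function $\ell$ minimizing the empirical 95% quantile of $|G-\ell|$. Put $b=C_0\beta arh$. The trial is *accepted* if this quantile is at most $b$ and
$$\langle\nabla\ell,e\rangle+\tfrac\alpha4|\nabla\ell|\ge a/4. \tag{4}$$
Run $C\lambda$ trials. The sets $\{|G-\ell|\le b\}$ have VC dimension $O(n)$, so w.h.p. their empirical and true masses differ by at most $0.04$ in every trial.

By Markov's inequality, with probability at least $0.89$ over $\omega$, both (2) and (3) have conditional failure probability at most $220\eta$, and $|z'-z|\le3rh\sqrt n$. Fix such an $\omega$. By Lemma 5, the empirical quantile is at most $b$. Hence $|G(X)-\ell(X)|\le b$ with probability at least $0.9$.

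The conditional law of $\hat X=P(t+\vartheta h)=(1-\vartheta)X+\vartheta X'$ is within $C\vartheta\sqrt n/\theta\le0.01$ of that of $X$ in total variation. So with probability at least $3/4$,
$$\ell(\hat X)-\ell(X)\ge ar\vartheta h/2-2b\ge ar\vartheta h/4.$$
Therefore, w.h.p., some trial has quantile at most $b$ and
$$\langle\nabla\ell,V+Z'\rangle\ge a/4. \tag{5}$$

**Step 4: the direction stays generic.** We claim that w.h.p. every trial satisfies
$$\langle\nabla\ell,W\rangle\le\tfrac\alpha4|\nabla\ell|,\qquad\text{where } W=V+Z'-e. \tag{6}$$
Together with (5), this shows that some trial is accepted.

Sample the randomness of all potential moves and trials in advance. A *history* specifies $y_0$, the move and segment used at each improvement, and one trial. There are $\exp(O(\lambda^2))$ histories. Each fixed history defines $z,\sigma,W,\ell$, whether or not the algorithm follows it.

For a fixed history, $z=Y+y_0+o$, where $(o,\sigma,W)$ is independent of $Y$. The lengths $r$ at least halve at each improvement. So w.h.p., by the norm bounds on the sampled Gaussian vectors, $|o|\le\sigma_0$ for all histories at once.

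Condition on all the scalar random choices. Then $\sigma$ is fixed, and $W$ is a centered isotropic Gaussian of variance at most $CJ\theta^2$. If the fit were made around $Y+y_0$ in place of $z$, then $\ell$ would be independent of $W$. In that case (6) would fail with probability at most $\pi=\exp(-c\alpha^2/(J\theta^2))$.

Shifting $Y$ by a vector of norm at most $\sigma_0$ has a likelihood ratio with second moment below 3. By Cauchy–Schwarz, the probability that $|o|\le\sigma_0$ and (6) fails is at most $\sqrt{3\pi}$. By the choice of $\theta$, a union bound over histories proves the claim.

**Step 5: removing the bias.** Take an accepted trial. By (4), $|\nabla\ell|\ge a/8$. Let $\psi$ be $G-\ell$ clipped to $[-2b,2b]$, and let $\mathcal E=\{|G-\ell|<2b\}$. For $X=z+\sigma\xi$, define
$$p=\Pr(X\in\mathcal E)\ge0.9,\qquad q=\mathbb E[\xi\psi(X)]/\sigma.$$
Gaussian integration by parts gives
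$$\nabla\ell+q/p=\mathbb E[\nabla G(X)\mid X\in\mathcal E].$$
The center $z$ is within $1/8$ of $[0,e]$, and $\Pr(\sigma|\xi|>1/8)\le64\sigma^2n$. By the hypothesis on $w$,
$$\langle\nabla\ell+q/p,w\rangle\le C\sigma^2n^2\le\alpha a/100.$$

Put $B=b/\sigma\le C\beta a/\theta$. Then $|q|\le2B$, and our choice of $\beta$ ensures $4B\sqrt n\le\alpha a/100$. Estimate $p,q$ by empirical means $\hat p,\hat q$ of $Cn\lambda$ fresh samples. By sub-Gaussian concentration, w.h.p.
$$|\hat p-p|\le0.1/\sqrt n,\qquad|\hat q-q|\le B,\qquad|\langle\hat q-q,w\rangle|\le B\sqrt n.$$
Set $\hat g=\nabla\ell+\hat q/\hat p$. Then $|\hat g-\nabla\ell|\le4B$ and $\langle\hat g,w\rangle\le\alpha a/100+2B\sqrt n$. In particular $|\hat g|\ge0.9|\nabla\ell|\ge a/10$. With (4), this shows that $g=\hat g/|\hat g|$ satisfies both required inequalities. ∎

Proposition 2, Corollary 4 and [2, 3] give all the upper bounds in Theorem 1.

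## 4. The lower bounds

As in [6, 11], we force the algorithm through a chain of subproblems. Here the subproblems must share the same coordinates, since there may be far more than $d$ of them.

We first build a *clock* that can be advanced only by learning a sequence of hidden vectors. We then conceal each vector behind a random convex problem. Finally we make gradients uninformative most of the time. All functions below have one-sided directional derivatives, and these obey the chain rule.

### 4.1 A clock in polylogarithmic dimension

Recursion is also used in [7] to lengthen chains, with constants that depend on the depth. Our recursion loses only a polynomial in the depth.

Let $J\ge1$, $K=J+10$ and $S=2^J-1$. The clock's variable $z$ consists of $J$ blocks in $\mathbb R^{n_0}$. A *key* is a uniformly random unit vector $v$ assigned to a fixed block $j$. We say that $z$ *misses* $v$ if $\langle z_j,v\rangle<(1+|z_j|)/8$.

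**Lemma 6.** There are numbers $D=O(KS)$ and $\delta_0=c/K$, checkpoints $0\le t_1<\dots<t_S\le D-10$ with gaps at least 10, and a $7K$-Lipschitz semialgebraic function $\tau$ determined by independent keys $v_1,\dots,v_S$, such that:

(a) $\tau(0)\ge-1$.

(b) For every ball of radius $\delta_0$ there is a vector $w$, with all blocks of norm at most 32, such that
$$\tau(z+sw)\ge\min\{\tau(z)+s,\ D+5\}$$
whenever $s\ge0$ and $z,z+sw$ lie in the ball.

(c) If $z$ misses $v_i,\dots,v_S$, then $\tau(z)<t_i+1$ and $\min\{\tau(z),t_i-2\}=\varphi_i(z)$. Here $\varphi_i$ is a function determined by $v_1,\dots,v_{i-1}$.

*Proof.* **One block.** For a key $v$ and $r\ge10$, define on $\mathbb R^{n_0}$
$$p(z)=2(r-|z-rv|)-|z|,\qquad q(z)=\max\{p(z),\,-1-|z|/4\}.$$
Both are 3-Lipschitz, and $-1-|z|/4\le q\le2r-|z|/4$.

If $z$ misses $v$, then $p(z)\le2\langle z,v\rangle-|z|<(1-3|z|)/4$. Considering $|z|<4$ and $|z|\ge4$ separately gives
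$$q(z)<1,\qquad\min\{q(z),-2\}=\min\{-1-|z|/4,\,-2\}. \tag{7}$$

If $q(z)\le r-1$, we claim that $q$ has derivative at least 1 throughout $B(z,c)$ along some $w_q$ with $|w_q|\le32$. Since $q(rv)=r$, we have $|z-rv|\ge1/3$. Let $\nu$ be the unit vector from $z$ toward $rv$. If $p(z)>-3/4$, then $q=p$ nearby and $w_q=2\nu$ works.

Otherwise $|z|\ge1/4$. Put $\hat z=z/|z|$ and $\gamma=\langle\nu,\hat z\rangle$. From $r\ge\langle rv,\nu\rangle=|z-rv|+\gamma|z|$ we get $0>p(z)\ge(2\gamma-1)|z|$, so $\gamma<1/2$. Along $\nu-\hat z$, the two branches of $q$ have derivatives $3(1-\gamma)$ and $(1-\gamma)/4$. Their gradients are $O(1)$-Lipschitz nearby, so $w_q=16(\nu-\hat z)$ works.

**Recursion.** Keep $K$ fixed and add one block at a time. Write $\|y\|=\frac14\max_j|y_j|$. In place of (a) we maintain the stronger statement
$$-1-\|y\|\le\tau(y)\le D+R-\|y\|,\qquad R\le28D/K. \tag{8}$$
With no blocks, take $D=K$, $R=6$, $\tau=K+6$, and no keys.

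Given independent copies $\tau^A,\tau^B$ on the existing blocks $y$, set
$$s_0=3+\frac{D+R}{K-1},\qquad D'=K(s_0-1)+2,\qquad D^+=D'+D,$$
$$r=10+\frac{D^++R}K,\qquad R^+=R+2r.$$
With a new block $z$, a new key $v$, and $q=q(z)$, define
$$\Gamma=\max\Big\{\min\{\tau^A(y)+(q-1)_+,\ D+q\},\ \ K(q-2)-\|y\|\Big\},$$
$$\tau^+=\min\{\Gamma,\ D'+\tau^B(y),\ D^++q\}.$$
List the keys of $A$, then $v$, then the keys of $B$. The checkpoints are those of $A$, then $D$, then those of $B$ shifted by $D'$.

The bounds on $\tau^+$ in (8) follow from those on $\tau^A,\tau^B,q$. Since $D^+\ge\max\{2D,2K,R\}$, we have $R^+\le(14+10+4)D^+/K$. Also $D^+\le(2+C/K)D+CK$, so the final $D$ is $O(K2^J)$.

A Lipschitz bound $\Lambda$ becomes $\max\{\Lambda+3,3K+1\}$, which stays below $7K$. Choose $\delta_0=c/K$ so that all these functions vary by less than $1/10$ on a ball of radius $\delta_0$.

Substituting (8) gives:

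1. If $q\ge s_0$, then $\Gamma=K(q-2)-\|y\|$.
2. If $q\le s_0+1$, then $\Gamma\le K(s_0-1)-\|y\|<D'+\tau^B$.
3. If $q\ge r-2$, then $\Gamma>D'+\tau^B$ and $D^++q>D^++5$.

To prove (b), consider $q$ at the center of the ball, and let $w^A,w^B$ be the directions given by induction. If $q>r-1$, use $(w^B,0)$ and item 3.

Otherwise use $w_q$ in the new block. For any direction $w_y$ in the old blocks with $\|w_y\|\le8$, the terms $D+q$, $D^++q$ and $K(q-2)-\|y\|$ increase at rate at least 1. Choose $w_y$ as follows.

- If $q\ge s_0+1/2$, take $w^B$. The term containing $\tau^A$ is inactive by item 1.
- If $2<q<s_0+1/2$, take $0$. The term containing $\tau^B$ is inactive by item 2, and $(q-1)_+$ increases at rate at least 1.
- If $q\le2$, take $w^A$. Again $\tau^B$ is inactive. The cap $D+5$ for $\tau^A$ is irrelevant, because $D+q<D+5$.

To prove (c), first suppose key $i$ is $v$ or belongs to $A$. Then $z$ misses $v$, so $q<1$ and $\tau^+=\min\{\tau^A,D+q\}$. The claim follows from (7) and induction. If key $i$ belongs to $B$, then $\Gamma$ and $q$ depend only on earlier keys, and induction applies to $\tau^B$. ∎

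### 4.2 The hard function

Let $\eta=10^{-3}$, $n\ge Cm\lambda$ and $n_0=\lceil C\lambda\rceil$. Throughout, $S$, $m$, $n$ and the number of queries are at most $\exp(O(\lambda))$.

Draw independent *rows* $a_{ij}\sim\mathcal N(0,\frac mnI_n)$ for $i\le S$ and $j\le m$. Put $u_i=-\frac1m\sum_ja_{ij}$. By Gaussian concentration, with probability at least $0.99$ all indices satisfy
$$|a_{ij}|\le2\sqrt m,\quad|u_i|\le2,\quad\langle a_{ij},u_i\rangle\le-1+\eta,\quad|\langle a_{ij},u_k\rangle|\le\eta\ \ (k\ne i). \tag{9}$$

Let $H=100\sqrt m$. For $x\in\mathbb R^n$ define
$$h_i(x)=\max_j\langle a_{ij},x\rangle,\qquad\sigma_i(x)=\max_{k\ge i,\ j}|\langle a_{kj},x\rangle|,\qquad\rho(x)=\eta(1+|x|),$$
$$P_i=\operatorname{clip}_{[-H,H]}(h_i+\rho),\qquad R_i=\min\{P_i,\ 2(\sigma_i-\rho)_+\},$$
with $\sigma_{S+1}=0$. Let $\chi(s)=\operatorname{clip}_{[0,1]}(s+4)$ and
$$b(s)=\begin{cases}0,&s\le-2,\\ s+2,&-2\le s\le1,\\ 3-2H(s-1),&s\ge1.\end{cases}$$
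Finally set
$$T_i(x,t)=b(t-t_i)+\chi(t-t_i)P_i(x)+(1-\chi(t-t_i))R_i(x),$$
$$\Phi(x,t)=\frac{|x|}{10}-t+\max\{0,T_1,\dots,T_S\},\qquad F(x,z)=\Phi\big(x,\min\{\tau(z),D\}\big).$$

Term $i$ switches on during the *waking window* $[t_i-4,t_i-3]$. It cancels the slope of $-t$ on the *plateau* $[t_i-2,t_i+1]$, which hides $v_i$. It is negative for $t\ge t_i+2$.

We have $F(0)-\inf F\le D+5$. Under (9), $F$ is $\Lambda$-Lipschitz with $\Lambda=CK\sqrt m$.

**Lemma 7.** Assume (9) and $\tau(z)\le D-1$. There is a vector of norm at most $C\sqrt K$ along which $F$ has derivative at most $-1$ throughout the open $\delta_0$-ball around $(x,z)$.

*Proof.* It suffices to obtain derivative at most $-c$. On the ball, $t=\tau$ ranges over an interval $I$ of length at most $1/5$, below $D$. It increases at rate at least 1 along the vector $w$ of Lemma 6(b).

*Case 1: $I$ meets no waking window or plateau.* Then $\partial_t\Phi\le-1$, and $(0,w)$ works.

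*Case 2: $I$ meets waking window $k$.* The terms with $i<k$ are negative. If $P_k-R_k\le1/2$ throughout the ball, then $\partial_t\Phi\le-1/2$ and $(0,w)$ works.

Otherwise, at some $y$ with $|y-x|\le\delta_0$,
$$\tfrac12<P_k-R_k\le\sigma_k+\rho-2(\sigma_k-\rho)_+\le\min\{2\rho,\ 3\rho-\sigma_k\}.$$
Hence $|y|\ge249$ and $\sigma_k(y)\le4\eta|y|$. Along $(-y/|y|,0)$, each $T_i$ with $i\ge k$ has derivative at most $10\eta$. The term $|x|/10$ has derivative at most $-0.09$.

*Case 3: $I$ meets plateau $k$.* The terms with $i<k$ are negative, $T_k=b+P_k$, and $T_i=R_i$ for $i>k$.

Suppose first that $h_k+\rho<H$ throughout the ball, and use $(u_k,w)$. Where $T_k$ is active, $P_k\ge-3$, so $P_k$ is not clipped. Since $b(t-t_k)-t$ is nonincreasing in $t$, (9) shows that $T_k-t$ has derivative at most $-1+3\eta$. The other candidates, $-t$ and $R_i-t$, have derivative at most $-1+6\eta$. The term $|x|/10$ adds at most $1/5$.

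Suppose instead that $h_k+\rho\ge H$ somewhere in the ball. Then $|x|\ge10$, and $T_k\ge0.9H-0.4H=H/2$ throughout. So at any point $x'$ of the ball, an active $P_k$ or $R_i$ is at least $H/2-3$. Its active branch $\phi$ is either the constant $H$, or a $5\sqrt m$-Lipschitz positively homogeneous function plus a constant of size at most $2\eta$. In the second case, Euler's identity gives
$$\langle\nabla\phi(x'),x\rangle\ge H/2-4-5\sqrt m\,\delta_0\ge0.$$
Thus $F$ has derivative at most $-0.09$ along $(-x/|x|,0)$. ∎

Define $F_i$ from $F$ by deleting all terms and rows of stages after $i$, and replacing $\min\{\tau,D\}$ by $\varphi_i$. It depends only on the keys and rows of earlier stages, and on $h_i(x)$ and $h_i(-x)$.

**Lemma 8.** Suppose $z$ misses $v_i,\dots,v_S$, and that $\sigma_{i+1}(x)<\rho(x)$ and $\langle u_i,x\rangle<\rho(x)$. Then $\tau(z)\le D-1$, and $F=F_i$ near $(x,z)$.

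*Proof.* The hypotheses are open conditions, and Lemma 6(c) gives $\tau<t_i+1$. So $T_k=R_k\le0$ for $k>i$. The later rows do not affect any $(\sigma_k-\rho)_+$.

Since $h_i(x)\ge-\langle u_i,x\rangle$, we have $P_i>0$. Therefore on plateau $i$,
$$\Phi=|x|/10-t_i+2+P_i,$$
which does not depend on $t$. We may thus replace $\tau$ by $\min\{\tau,t_i-2\}=\varphi_i$. ∎

### 4.3 The cost of one stage

Let $A$ be an $m\times n$ standard Gaussian matrix with rows $A_j$, and let $u=-(mn)^{-1/2}\sum_jA_j$. This is one stage with its rows rescaled.

Consider the following game. In each round the player chooses $x$, and an independent coin lands heads with probability $p$.

- *With values:* the player learns the largest and smallest entries of $Ax$ and the least indices attaining them. On heads, the player also learns those two rows.
- *Without values:* the player learns all this on heads, and nothing on tails.

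Define
$$T_0=\big\lfloor c\min\{mn/\lambda,\ m/p\}\big\rfloor\ \text{ with values},\qquad T_0=\lfloor cm/p\rfloor\ \text{ without}.$$
With values we allow $p=0$.

**Lemma 9.** With probability at least $0.98$, each of the first $T_0$ choices satisfies $\langle u,x\rangle\le\eta|x|$.

Posterior means were used for exact-value convex lower bounds in [10]. We control them by a counting argument.

*Proof.* Condition on the player's random seed and all the coins. Let $I$ be the number of rounds that give information and $I'$ the number of heads. There are at most $m^{2I}$ possible strings of reported indices.

For a fixed string $\iota$, run the player with those indices, reporting the corresponding true entries and rows. This run makes at most $M=2I+2nI'$ adaptive linear measurements, each of a single row. Given their outcomes, the rows are independent Gaussians on affine subspaces. The event that $\iota$ is the true string is then an intersection of halfspaces, each involving a single row. So in the real game, given any transcript, the rows are independent and (F2) applies.

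Let $\bar A$ be the final posterior mean. Regard $U=\bar A/\|\bar A\|_F$ as a function of the transcript, taking an arbitrary unit matrix where it is undefined. Let $U_\iota$ be its value in run $\iota$.

Treat $\langle A,U_\iota\rangle$ as one more measurement, and orthonormalize the measurements in order. This shows that $\langle A,U_\iota\rangle^2$ is bounded by a $\chi^2_{M+1}$ variable. Since $\|\bar A\|_F$ is the posterior mean of $\langle A,U\rangle$,
$$\mathbb E\|\bar A\|_F^2\le\mathbb E\max_\iota\langle A,U_\iota\rangle^2\le C(M+1+I\log m).$$

Let $\bar u_t$ be the posterior mean of $u$ after $t$ rounds. The rows are independent under the posterior, so
$$mn\,\mathbb E|\bar u_{T_0}|^2=mn-\sum_j\mathbb E\operatorname{tr}\operatorname{Cov}(A_j\mid\text{transcript})=\mathbb E\|\bar A\|_F^2.$$
Now average over the coins, using $\mathbb EI'=pT_0$. For small $c$, we get $\mathbb E|\bar u_{T_0}|^2\le\eta^2/400$.

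By Doob's inequality, $\max_t|\bar u_t|\le\eta/2$ with probability at least $0.99$. By (F2), the choice made after round $t$ has $\langle u-\bar u_t,x\rangle>\eta|x|/2$ with probability at most $\exp(-\eta^2n/8)$. A union bound finishes the proof. ∎

### 4.4 The costs add

An *erasure oracle* for $F$ returns $\nabla F$ with probability $p$, independently at each query. In the version with values, it also always returns $F$.

Let $\mathcal Z$ be the set of points where $F$ is not locally $C^1$ or where $\langle a_{ij},x\rangle=\langle a_{ij'},x\rangle$ for some $i$ and $j\ne j'$. Since $F$ is semialgebraic, $\mathcal Z$ is almost surely a null set.

**Proposition 10.** Consider an algorithm making fewer than $ST_0/2$ queries to the erasure oracle. If $p>0$, assume that it almost surely avoids $\mathcal Z$. Then with probability at least $0.95$, all its queries satisfy $\tau(z)\le D-1$.

*Proof.* Run the algorithm against a simulator with a counter $i$, initially 1. On a query $(x,z)$, the simulator increments $i$ for as long as $\langle u_i,x\rangle\ge\rho(x)$. It halts if $i$ exceeds $S$. Otherwise it answers using $F_i$. For gradients, it replaces $h_i(x)$ and $h_i(-x)$ by the linear functions given by the two reported rows.

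When the counter reaches $i$, the rows of stage $i$ are independent of the past. The simulator's subsequent answers can be computed from earlier stages and the game of §4.3. By Lemma 9, stage $i$ ends within $T_0$ rounds with probability at most $0.02$.

By Markov's inequality, half or more of the stages end this quickly with probability at most $0.04$. Every other completed stage answers at least $T_0$ queries. So the simulator halts with probability at most $0.04$.

Queries answered while the counter is at most $k$ are generated without using $v_k$. The probability that a given query is of this kind and fails to miss $v_k$ is at most $\exp(-n_0/128)$. Likewise, queries answered while the counter is below $k$ are generated without using the rows of stage $k$. The corresponding probability that $|\langle a_{kj},x\rangle|\ge\rho(x)$ is at most $2\exp(-\eta^2n/2m)$. The union of all these events has probability at most $0.01$.

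Outside these events, Lemma 8 applies to every query. By induction on the queries, the simulated and real runs then agree almost surely. ∎

### 4.5 Erasing exact gradients

Random erasure of gradient information underlies the stochastic lower bounds of [12]. We show that the exact oracle of a single Lipschitz function can imitate it.

Let $(\psi_k)$ list the products of $1$ or a coordinate function with a smooth bump that equals 1 on a rational ball and vanishes outside its double. Normalize each in $C^1$, and put $G=c\sum_k2^{-k}\gamma_k\psi_k$ with independent standard Gaussians $\gamma_k$. Then $\|G\|_{C^1}\le1$ with probability at least $0.99$. At any finite set of distinct points, the values and gradients of $G$ have a nondegenerate Gaussian law.

Fix $p\in(0,1]$ and $\beta>0$. Let $s_h$ be the continuous staircase with $s_h(0)=0$, slope $1/p$ on the intervals $[kh,(k+p)h]$ for $k\in\mathbb Z$, and slope 0 elsewhere. Then $|s_h(t)-t|\le h$.

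Write $y=(x,z)$ and $X=(y,y_0)$, where $y_0$ is a new coordinate with unit vector $e_0$. Take independent copies $G_1,G_2$ of $G$, and $\zeta$ uniform in $B(0,1/\Lambda)$. Define
$$f_h(X)=-y_0+s_h\big(F(y+\zeta)+y_0+\sqrt h\,G_1(X)\big)+\beta G_2(X).$$

The *ideal oracle* draws a fresh $B\sim\mathrm{Bernoulli}(p)$ at each query. It returns the value and gradient
$$F(y+\zeta)+\beta G_2(X),\qquad-e_0+\tfrac Bp\big(\nabla F(y+\zeta)+e_0\big)+\beta\nabla G_2(X).$$
After sampling $\zeta$ and $G_2$, it can be simulated with one erasure query per call. The same holds without values. Undefined gradients may be set to zero.

**Lemma 11.** Fix an algorithm making $T$ distinct queries, with or without values. As $h\to0$, the joint law of the rows, keys, $\zeta$, random seed and transcript under $f_h$ converges in total variation to that under the ideal oracle. Under the ideal oracle, almost surely no query has $y+\zeta\in\mathcal Z$.

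*Proof.* Fix the seed. A sequence of answers $\mathbf a$ determines distinct queries $X_1,\dots,X_T$. Let $\gamma_{\mathbf a}$ be the joint Gaussian density of the observed values and gradients of $\beta G_2$ at these points. Let $\mu_h(\mathbf a)$ be the corresponding data for $f_h-\beta G_2$.

Condition on everything except $G_2$. Multiplying the successive conditional densities shows that the transcript has Lebesgue density $\gamma_{\mathbf a}(\mathbf a-\mu_h(\mathbf a))$. The same formula holds for the ideal oracle, given its coins.

Fix $\mathbf a$ and the rows and keys. For almost every $\zeta$, all the points $y_k+\zeta$ lie outside $\mathcal Z$. By Fubini's theorem, this proves the last assertion.

The vector $(G_1(X_k))_k$ has a density. By the Riemann–Lebesgue lemma, the phases
$$\frac{F(y_k+\zeta)+y_{0,k}}h+\frac{G_1(X_k)}{\sqrt h}\pmod 1$$
converge in law to independent uniform variables. So $\mu_h(\mathbf a)$ converges in law to its ideal counterpart.

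Since $\gamma_{\mathbf a}$ is bounded and continuous, the transcript density averaged over $G_1$ converges almost everywhere to the ideal density. Scheffé's lemma gives convergence in total variation. ∎

### 4.6 Proof of the lower bounds in Theorem 1

Count an algorithm's output as one more query, and omit repeated queries.

**Values only.** Use $F$ itself, with $p=0$. By Proposition 10, Lemma 7 and (9), an algorithm making fewer than $ST_0/2$ queries fails on some instance satisfying (9): with probability above $1/3$, its output is not $(\delta_0/2,c/\sqrt K)$-stationary.

**Gradients, with or without values.** Use $f_h$ with $\beta=c/\sqrt K$. Suppose (9) holds and $\|G_1\|_{C^1},\|G_2\|_{C^1}\le1$. This has probability at least $0.97$. Then $f_h$ is $O(\Lambda/p)$-Lipschitz and differs from $F(y+\zeta)$ by $O(1)$. So its initial gap is $O(D)$.

Suppose Lemma 7 gives a direction $w$ at $y+\zeta$. For small $h$, the argument of $s_h$ decreases along $(w,\frac12)$ throughout the $\delta_0$-ball. Since $s_h$ is nondecreasing, $f_h$ has derivative at most $-\frac12+\beta(|w|+1)\le-\frac14$ there. Hence $X$ is not $(\delta_0/2,c/\sqrt K)$-stationary.

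Fix an algorithm making fewer than $ST_0/2$ queries, and then take $h$ small enough. By Proposition 10 and Lemma 11, with probability at least $0.9$ the function $f_h$ satisfies the above bounds and the output is not stationary. So the algorithm fails with probability above $1/3$ on some such function.

**Parameters.** In these instances, the ratio corresponding to $N$ is at most $CK^{5/2}S$. The ratio corresponding to $\kappa$ is at most $CK^{3/2}\sqrt m$ for $F$, and at most $CK^{3/2}\sqrt m/p$ for $f_h$.

Take the largest $J$ with $CK^{5/2}2^J\le N$. Then $K=O(\lambda)$ and $S\ge cN/\lambda^{5/2}$. The clock uses $Jn_0=O(\lambda^2)$ coordinates. Give all the remaining coordinates, apart from $y_0$, to $x$, so that $n\ge d/2$. Set
$$m=\big\lfloor c\min\{d/\lambda,\ \kappa^2/\lambda^3\}\big\rfloor,$$
and for $f_h$ set $p=C\lambda^{3/2}\sqrt m/\kappa\le1$. The hypotheses of Theorem 1 make $m$ larger than any required constant. After rescaling, the instances belong to the prescribed class.

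Finally,
$$\frac{mn}\lambda\ge\frac{c\,d\min\{d,\kappa^2\}}{\lambda^4},\qquad\frac mp\ge\frac{c\,\kappa\min\{\sqrt d,\kappa\}}{\lambda^3}.$$
Up to constants, $T_0$ is the first quantity for values, the second for gradients, and their minimum for both. Multiplying by $S/2$ gives the three lower bounds. ∎

## References

1. J. Zhang, H. Lin, S. Jegelka, S. Sra, A. Jadbabaie. Complexity of finding stationary points of nonsmooth nonconvex functions. ICML 2020.
2. A. Cutkosky, H. Mehta, F. Orabona. Optimal stochastic non-smooth non-convex optimization through online-to-non-convex conversion. ICML 2023.
3. G. Kornowski, O. Shamir. An algorithm with optimal dimension-dependence for zero-order nonsmooth nonconvex stochastic optimization. JMLR, 2024.
4. D. Davis, D. Drusvyatskiy, Y. T. Lee, S. Padmanabhan, G. Ye. A gradient sampling method with complexity guarantees for Lipschitz functions in high and low dimensions. arXiv:2112.06969.
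5. G. Kornowski, O. Shamir. On the complexity of finding small subgradients in nonsmooth optimization. 2022.
6. G. Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780.
7. Y. Xia, X.-T. Yuan. On global joint lower bounds in zeroth-order nonconvex optimization. arXiv:2610.19652.
8. G. Kornowski. The exponential price of determinism in nonsmooth nonconvex optimization. arXiv:2609.23837.
9. Y. Ding, Y. Yuan. Exponential deterministic query complexity of Goldstein stationarity. arXiv:2609.38082.
10. H. Zhang, C. Zhang, Z. Qi, Z. Lin. Near-optimal lower bounds for randomized algorithms in exact value zeroth-order convex optimization. arXiv:2607.16558.
11. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. Math. Program., 2020.
12. Y. Arjevani, Y. Carmon, J. Duchi, D. Foster, N. Srebro, B. Woodworth. Lower bounds for non-convex stochastic optimization. Math. Program., 2023.
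13. Y. T. Lee, A. Sidford, S. Vempala. Efficient convex optimization with membership oracles. arXiv:1706.07357.
14. J. C. H. Lee, P. Valiant. Optimizing star-convex functions. arXiv:1511.04466.
15. D. Preiss. Differentiability of Lipschitz functions on Banach spaces. J. Funct. Anal., 1990.
16. M. Blum, M. Luby, R. Rubinfeld. Self-testing/correcting with applications to numerical problems. J. Comput. Syst. Sci., 1993.
17. L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. Random Struct. Algorithms, 2007.
18. M. Ledoux. *The Concentration of Measure Phenomenon.* AMS, 2001.
19. R. Kannan, L. Lovász, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. Discrete Comput. Geom., 1995.
20. R. O'Donnell. *Analysis of Boolean Functions*, Chapter 11. Cambridge University Press, 2014.
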